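\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{theorem}{Theorem}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Id}{\mathrm{Id}}
\def\proof{\paragraph{Proof.}}

\title{Affine umbilics and inflection points of convex surfaces\\ -- \\ the conjectures of Carath\'eodory and Loewner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the equiaffine versions of the conjectures of Carath\'eodory and Loewner. They are true in the real analytic category: an isolated affine umbilic of a convex surface has index at most one, and every ovaloid has at least two affine umbilics. This holds for the Blaschke normal and for every other analytic equiaffine transversal field. The same argument proves the analytic Carath\'eodory and Loewner conjectures for locally strictly convex surfaces in $\R^4$ and for surfaces in normed spaces. In the smooth category the affine conjectures are false: we construct ovaloids whose Blaschke normal has a single umbilic, and affine umbilics of arbitrarily large index. We end with some questions.
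\end{abstract}

\section{Introduction} \label{sec:intro}

This paper is about the least number of umbilics that a convex surface can have in equiaffine geometry.

Let $x:M\to\R^3$ be a surface of positive Gauss curvature; if $M$ is closed, it is called an ovaloid. A transversal vector field $\xi$ along $x$ is \emph{equiaffine} if its derivatives are tangent to the surface, that is,
$$
d\xi=-dx\circ S
$$
for an endomorphism $S$ of $TM$. The Euclidean unit normal is one example. Another is the Blaschke normal, which is invariant under volume preserving affine maps, see \cite{NS}.

The operator $S$ is diagonalizable with real eigenvalues $\kappa_1\geq\kappa_2$. The points where $\kappa_1=\kappa_2$ are the \emph{umbilics} of $(x,\xi)$; those of the Blaschke normal are the \emph{affine umbilics}. Away from them the eigenspaces form two line fields, and the common index of these fields at an isolated umbilic is its \emph{index}, a half-integer.

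For the Euclidean normal, Carath\'eodory conjectured that an ovaloid has at least two umbilics. By the Poincar\'e--Hopf theorem, this follows from the conjecture of Loewner that the index is at most one. The real analytic case is the subject of the papers of Hamburger \cite{Ha}, Bol \cite{Bol}, Klotz \cite{Kl}, Titus \cite{Ti} and Ivanov \cite{Iv}; see also \cite{Gu}. Smooth counterexamples were announced this year by Alp\"oge, who credits J.-P.~Smith, and a self-contained construction was given by Ando and Umehara \cite{AU}.

The same two questions for equiaffine fields were studied by Craizer and Garcia \cite{CG}, who proved the index bound for semi-homogeneous umbilics. They are closely related to a problem in four dimensions. A surface in $\R^4$ is \emph{locally strictly convex} if at each point one of its second fundamental forms is definite. Such a surface carries two fields of asymptotic lines, whose singularities are the \emph{inflection points}. Garcia, Mochida, Romero Fuster and Ruas \cite{GMRR} showed that a generic locally convex sphere has at least four of them. The conjecture is that there are always at least two, and that an isolated one has index at most one. Gutierrez and Ruas \cite{GR} proved this bound under a non-degeneracy condition on a Newton polygon. The classical problem corresponds to surfaces that lie in the round sphere $S^3$.

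Call an umbilic, placed at the origin of a chart $z$, \emph{of finite type} if
\begin{equation} \label{eq:loj}
\kappa_1-\kappa_2\geq c|z|^N
\end{equation}
near the origin, for some $c>0$ and some positive integer $N$.

\begin{remark} \label{rmk:loj}
{\rm
If $S$ is real analytic, then every isolated umbilic is of finite type. This is the \L ojasiewicz inequality \cite{BM} for the analytic function $(\kappa_1-\kappa_2)^2=(\operatorname{tr} S)^2-4\det S$.
}
\end{remark}

\paragraph{Main results}

In Theorem \ref{thm:affine} we prove that an umbilic of finite type of an equiaffine field has index at most one. In particular, every real analytic ovaloid has at least two affine umbilics. No non-degeneracy assumption is made.

Theorem \ref{thm:four} is the corresponding statement in $\R^4$: an isolated inflection point of a real analytic, locally strictly convex surface has index at most one, and a sphere of this kind has at least two inflection points. Theorem \ref{thm:norm} treats analytic spheres, convex or not, in normed spaces.

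All three follow from Theorem \ref{thm:local}, which concerns the eigenlines of the Hessian of a function with respect to an arbitrary Riemannian metric. We restrict the function to small circles, where it satisfies an approximate Hill equation, and we apply Sturm comparison.

Theorem \ref{thm:smooth} shows that analyticity is needed. There are smooth ovaloids, arbitrarily $C^\infty$-close to the round sphere, with exactly one affine umbilic, and every half-integer greater than one is the index of an isolated affine umbilic.

Several ingredients come from the Euclidean theory. For homogeneous functions, sign arguments of Sturm type go back to Loewner \cite{Lo} and Titus \cite{Ti}. Puiseux expansions along branches are used in all the classical proofs, and the passage from (\ref{eq:loj}) to the analytic case is as in \cite{GMS}. The proof of Theorem \ref{thm:smooth} adapts the construction of Alp\"oge and Smith to an operator of fourth order.

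\section{The index as a winding number} \label{sec:wind}

In this section we set up the local problem. Let $g$ be a smooth function near the origin of $\R^2$, let $\Hess g$ be its matrix of second partial derivatives, and let $h$ be a smooth field of positive definite symmetric matrices. Umbilics, their index and finite type are defined for the pair $(g,h)$ by means of the operator
$$
S=h^{-1}\Hess g.
$$
We assume that $\Hess g(0)=0$ and that the origin is an umbilic of finite type.

\begin{lemma} \label{lm:trunc}
If $g$ and $h$ are replaced by their Taylor polynomials of degree $2N+2$, then the origin remains an isolated umbilic of the same index.
\end{lemma}

\proof
Along the linear homotopy between the two pairs, $S$ changes by $O(|z|^{2N+1})$. Hence its discriminant stays above $\frac12c^2|z|^{2N}$ in a fixed neighborhood of the origin, and the eigenlines vary continuously on the punctured neighborhood.
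\proofend

We may also make a linear change of coordinates and subtract an affine function from $g$.

\begin{convention}
Until the end of Section \ref{sec:sectors}, $g$ and $h$ are real analytic, $h(0)=\Id$, $g=O(|z|^3)$, and the origin is an isolated umbilic.
\end{convention}

We use polar coordinates $z=re$, where $e=(\cos\theta,\sin\theta)$ and $n=(-\sin\theta,\cos\theta)$. A prime denotes $\partial/\partial\theta$, and we write $\partial=r\,\partial/\partial r$. The entries of $G:=r^2\Hess g$ in the frame $(e,n)$ are
\begin{equation} \label{eq:G}
G_{11}=\partial^2g-\partial g,\qquad G_{12}=\partial g'-g',\qquad G_{22}=g''+\partial g,
\end{equation}
and those of $h$ are $h_{ij}=\delta_{ij}+O(r)$. Set
$$
\lambda=\frac{G_{11}}{h_{11}},\qquad q=G_{12}-\lambda h_{12},\qquad p=G_{22}-\lambda h_{22},
$$
so that
\begin{equation} \label{eq:pq}
(G-\lambda h)e=qn,\qquad (G-\lambda h)n=qe+pn.
\end{equation}
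The functions $\lambda,p,q$ are analytic in $(r,\theta)$ near the circle $r=0$, and they are $O(r^3)$. For $r>0$, the umbilics are the common zeros of $p$ and $q$. Thus $p+iq\neq0$ for small $r>0$.

\begin{lemma} \label{lm:wind}
The index of the origin equals $1-d/2$, where $d$ is the winding number of the loop $\theta\mapsto p+iq$ for small $r>0$.
\end{lemma}

\proof
The eigenlines of $S$ are those of $h^{-1}(G-\lambda h)$. The form $G-\lambda h$ is non-zero and not definite, so it is proportional to no positive definite form. Hence we may deform the factor $h^{-1}$ to $\Id$. By (\ref{eq:pq}), an eigenline of $G-\lambda h$ makes the angle $\frac12\arg(-p+2iq)$ with $e$. It turns by $-\pi d$ relative to $e$, and $e$ turns by $2\pi$.
\proofend

Our goal is therefore to show that $d\geq0$.

\section{An approximate Hill equation} \label{sec:hill}

By a \emph{Puiseux function} we mean a convergent power series in $r^{1/k}$, for some $k$, considered for small $r>0$. Write $D=r\,d/dr$. A non-zero Puiseux function $f$ is asymptotic to $cr^v$, where $c\ne0$ and $v\geq 0$ is its \emph{order}. It has constant sign, and
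\begin{equation} \label{eq:order}
Df=(v+o(1))f,\qquad D^2f=(v^2+o(1))f.
\end{equation}
In particular, $Df=O(f)$ and $Df\to0$. Here and below, $o(1)$ is a quantity that tends to zero with $r$.

An \emph{arc} is a curve $\theta=\theta(r)$ given by a Puiseux function. Analytic functions of $(r,\theta)$ restrict to Puiseux functions on arcs. Their integrals in $\theta$ between two arcs are Puiseux functions as well. We use two standard facts, see \cite{BM}.
\begin{itemize}
\item (Newton--Puiseux) For small $r>0$, the zero set of a non-zero analytic function of $(r,\theta)$ is a finite union of disjoint arcs.
\item (Curve selection) A semianalytic subset of $\{r>0\}$ whose closure meets $\{r=0\}$ contains an arc.
\end{itemize}
By the second fact, an inequality between analytic functions, or their absolute values, holds on a semianalytic set for all small $r$ as soon as it eventually holds along each arc in this set.

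\begin{lemma} \label{lm:arc}
Fix an arc, and let $v,\tilde v\geq3$ be the orders of $g$ and $g'$ along it (if one of these functions vanishes identically on the arc, take its order to be $3$). Then, along the arc,
\begin{align}
g''&=\big(v(v-2)+o(1)\big)g+o(1)g'+\big(1+o(1)\big)p, \label{eq:hill}\\
q&=\big(\tilde v-1+o(1)\big)g'+o(1)g+o(1)p, \label{eq:q}\\
\lambda&=\big(v(v-1)+o(1)\big)g+o(1)g'+o(1)p. \label{eq:lambda}
\end{align}
\end{lemma}

\proof
The orders are at least $3$ because $g,g'=O(r^3)$. Let $\sigma=D\theta$. Then $\sigma\to0$, $D\sigma\to0$, and $Df=\partial f+\sigma f'$ for every function $f(r,\theta)$ restricted to the arc. Therefore
$$
\partial g=Dg-\sigma g',\qquad \partial g'=Dg'-\sigma g'',\qquad
\partial^2g=D^2g-D(\sigma g')-\sigma Dg'+\sigma^2g''.
$$
By (\ref{eq:G}) and (\ref{eq:order}),
$$
G_{11}\equiv v(v-1)g,\qquad G_{12}\equiv(\tilde v-1)g',\qquad G_{22}\equiv g''+vg,
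$$
where $\equiv$ means equality up to terms $o(1)g+o(1)g'+o(1)g''$. Since $h_{ij}\to\delta_{ij}$, we obtain
$$
\lambda\equiv v(v-1)g,\qquad q\equiv(\tilde v-1)g',\qquad p\equiv g''-v(v-2)g.
$$
Solving the last relation for $g''$ gives (\ref{eq:hill}). Substituting (\ref{eq:hill}) into the other two gives (\ref{eq:q}) and (\ref{eq:lambda}).
\proofend

The coefficient $v(v-2)$ in (\ref{eq:hill}) depends on the arc, but it is never less than $3$. This suffices for a Riccati inequality that holds on whole circles. Where $g\neq0$, set
$$
w=\frac{g'}{g}.
$$

\begin{lemma} \label{lm:ric}
For all small $r>0$, one has $w'\geq1$ at every point where $g<0$, $p\leq0$ and $|w|\leq1$.

Consequently, consider an interval of a small circle on which $g<0$ and $p\leq0$. If $w\geq c$ at one point, where $|c|\leq1$, then $w\geq c$ at all later points of the interval.
\end{lemma}

\proof
The three conditions define a semianalytic set. Along an arc in this set, (\ref{eq:hill}) gives $g''/g\geq3+o(1)$, and hence $w'=g''/g-w^2\geq2+o(1)$. Now apply curve selection to the inequality $gg''-g'^2\geq g^2$. The second claim holds since $w'>0$ wherever $w=c$.
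\proofend

\section{Sectors and the index bound} \label{sec:sectors}

If $p$ vanishes identically, or has no zeros for small $r>0$, then $d=0$. Otherwise its zero set consists of finitely many arcs. They cut a small punctured disc into \emph{sectors}, and $p$ has a constant sign inside each sector. On each of these arcs $q$ has a constant non-zero sign, and $g$ is positive, negative, or identically zero.

Fix a sector $\theta_0(r)<\theta<\theta_1(r)$. The subscripts $0$ and $1$ denote restriction to its two boundary arcs; thus $p_0=p_1=0$. All statements are for small $r$.

\begin{lemma} \label{lm:neg}
Suppose that $p<0$ in the sector, $q_1>0$, and $g_1\leq0$. Then $g<0$ and $w\leq1$ on $[\theta_0,\theta_1)$. Moreover, one of the following holds:
\begin{enumerate}
\item[(i)] $g_1<0$ and $w_1\leq o(1)$;
\item[(ii)] $g_1\equiv0$ and, on each circle, $w\to-\infty$ as $\theta\uparrow\theta_1$.
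\end{enumerate}
\end{lemma}

\proof
If $g_1<0$, divide (\ref{eq:q}) by $g_1$ to get (i). If $g_1\equiv0$, then (\ref{eq:q}) gives $g_1'>0$, which implies (ii). In both cases $g<0$ and $w<1$ just before $\theta_1$.

Fix $r$, and let $(\theta_*,\theta_1)\subset(\theta_0,\theta_1)$ be the largest interval ending at $\theta_1$ on which $g<0$. By Lemma \ref{lm:ric}, $w<1$ on this interval. As $w=(\log|g|)'$, the function $\log|g|$ stays bounded below when $\theta$ decreases to $\theta_*$. Hence $g(\theta_*)<0$, and so $\theta_*=\theta_0$.
\proofend

The next proposition is the main step. Formula (\ref{eq:q}) does not determine the sign of $q$ where $g'$ is much smaller than $g$. This can happen on both sides of a thin cusp-shaped sector, and then we compare the two sides directly.

\begin{proposition} \label{prop:sector}
In every sector the following implications hold.
\begin{enumerate}
\item[(a)] If $p<0$, $q_1>0$ and $g_1\leq0$, then $q_0>0$ and $g_0<0$.
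\item[(b)] If $p>0$, $q_0>0$ and $g_0\geq0$, then $q_1>0$ and $g_1>0$.
\end{enumerate}
\end{proposition}

\proof
Replace $g(r,\theta)$ by $-g(r,-\theta)$, and $h$ by its mirror image. This changes the signs of $g$ and $p$, preserves $q$, and exchanges the boundary arcs. So (b) follows from (a).

In (a), we have $g_0<0$ by Lemma \ref{lm:neg}. Assume, for a contradiction, that $q_0<0$.

\medskip
\underline{The sector is thin.} Dividing (\ref{eq:q}) by $g_0$ gives $w_0\geq-o(1)$. By Lemma \ref{lm:ric}, $w\geq-1$ on $[\theta_0,\theta_1)$, which excludes case (ii) of Lemma \ref{lm:neg}. Thus $g<0$ and $|w|\leq1$ on the closed sector, and hence $w'\geq1$ there. It follows that
$$
-o(1)\leq w_0\leq w\leq w_1\leq o(1),\qquad \delta:=\theta_1-\theta_0\leq w_1-w_0\to0.
$$
Therefore $g'=o(1)g$ and $g=(1+o(1))g_0$, uniformly in the closed sector.

In particular, $g$ has the same order $v$ on all arcs in the closed sector. By (\ref{eq:q}) and (\ref{eq:lambda}), for every $\eps>0$ the inequality
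$$
|q|+|\lambda-v(v-1)g|\leq\eps(|g|+|p|)
$$
eventually holds on each such arc. By curve selection, it holds on the whole closed sector for small $r$. We conclude that $\lambda_0$ is negative of order $v$, and that
\begin{equation} \label{eq:unif}
|q|+|\lambda-\lambda_0|=o(1)\,(|\lambda_0|+|p|)\qquad\text{uniformly in the sector.}
\end{equation}

Let $z_0(r),z_1(r)\in\R^2$ be the points of the boundary arcs. Introduce the Puiseux functions
$$
\Lambda=\frac{\lambda_0}{r^2}<0,\qquad A=|\lambda_0|\,\delta>0,\qquad P=-\int_{\theta_0}^{\theta_1}p\ d\theta>0,
$$
and two vectors, whose Cartesian components are also Puiseux functions:
$$
U=\int_{\theta_0}^{\theta_1}hz'\ d\theta,\qquad W=\nabla g(z_1)-\nabla g(z_0)-\Lambda U.
$$
The vectors $t_i=Dz_i/r=e_i+(D\theta_i)n_i$ are tangent to the boundary arcs. Let $m$ be the vector $h_1t_1$ rotated by $\pi/2$. Since $D\theta_i\to0$ and $\delta\to0$, we have
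$$
m\cdot h_1t_1=0,\qquad m=n_1+o(1)=n_0+o(1).
$$
We estimate $r\,m\cdot DW$ in two ways.

\medskip
\underline{Integrating first.} Since $z'=rn$, formula (\ref{eq:pq}) gives
$$
rW=\int_{\theta_0}^{\theta_1}(G-\lambda_0h)n\ d\theta=\int_{\theta_0}^{\theta_1}\big(pn+qe+(\lambda-\lambda_0)hn\big)\ d\theta.
$$
By (\ref{eq:unif}), $rW=-Pn_1+X$, where $X=o(P+A)$. The components of $X$ are Puiseux functions, so $DX=o(P+A)$ as well. Next, $Dn_1\to0$, and $DP-P\geq P$ because $P$ has order at least $3$. From $rDW=D(rW)-rW$ we obtain
\begin{equation} \label{eq:upper}
r\,m\cdot DW\leq-P+o(P+A).
\end{equation}

\underline{Differentiating first.} In Cartesian components, $\partial h$ and $h'$ are $O(r)$. Hence $\partial(hz')=(hz)'+O(r^2)$, and so
$$
DU=h_1Dz_1-h_0Dz_0+O(r^2\delta).
$$
It follows that
$$
rDW=(G_1-\lambda_0h_1)t_1-(G_0-\lambda_0h_0)t_0-r(D\Lambda)U+O(rA).
$$
Take the scalar product with $m$. In the first term we may then replace $\lambda_0$ by $\lambda_1$, since $m\cdot h_1t_1=0$. By (\ref{eq:pq}) and $p_i=0$,
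$$
m\cdot(G_i-\lambda_ih_i)t_i=q_i\ m\cdot\big(n_i+(D\theta_i)e_i\big)=(1+o(1))q_i,\qquad i=0,1.
$$
As $q_0<0<q_1$, the first two terms contribute positively. In the third term, $D\Lambda=(v-2+o(1))\Lambda$ and $U=r\delta(n_1+o(1))$, so it contributes $(v-2+o(1))A$. Since $v\geq3$,
\begin{equation} \label{eq:lower}
r\,m\cdot DW\geq A+o(A).
\end{equation}

Together, (\ref{eq:upper}) and (\ref{eq:lower}) give $P+A\leq o(P+A)$, a contradiction.
\proofend

We can now prove the local theorem.

\begin{theorem} \label{thm:local}
Let $g$ be a smooth function with $\Hess g(0)=0$, and let $h$ be any smooth Riemannian metric near $0\in\R^2$. If the origin is an umbilic of finite type of $h^{-1}\Hess g$, then its index is at most one. In particular, this holds if $g$ and $h$ are real analytic and the umbilic is isolated.
\end{theorem}

\proof
By Section \ref{sec:wind}, we need to show that $d\geq0$. Across a sector, the argument of $p+iq$ changes by $0$ if $q_0$ and $q_1$ have the same sign, and by $\pm\pi$ otherwise. So $d=0$ if $q$ has the same sign on all the arcs of $\{p=0\}$.

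Otherwise, consider a maximal run of consecutive arcs on which $q>0$. The sector entering the run contributes $\pi$ if $p>0$ there, and $-\pi$ if $p<0$. The sector leaving the run contributes $\pi$ if $p<0$ there, and $-\pi$ if $p>0$. The sum of these contributions over all runs is $2\pi d$. It suffices to show that the two contributions of one run are not both $-\pi$.

Suppose that $p<0$ in the entering sector. There $q_0<0<q_1$, so Proposition \ref{prop:sector}(a) forces $g>0$ on the first arc of the run. The inequality $g>0$ then passes from each arc of the run to the next: by (a) if $p<0$ between them, and by (b) if $p>0$. Hence in the leaving sector we have $g_0>0$ and $q_0>0>q_1$. By (b), $p$ cannot be positive there, so this sector contributes $\pi$.
\proofend

\begin{remark}
{\rm
The assumption $\Hess g(0)=0$ cannot be omitted. If $g=\frac12|z|^2$, then $S=h^{-1}$ is an arbitrary positive definite matrix field, and every index occurs.
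}
\end{remark}

\section{Three Carath\'eodory theorems} \label{sec:geom}

We begin with equiaffine geometry.

\begin{theorem} \label{thm:affine}
Let $\xi$ be a smooth equiaffine field along a smooth surface of positive Gauss curvature in $\R^3$. Then every umbilic of finite type has index at most one.

If the surface is a real analytic ovaloid and $\xi$ is real analytic, then there are at least two umbilics. In particular, every real analytic ovaloid has at least two affine umbilics.
\end{theorem}

\proof
Choose linear coordinates in which the tangent plane at the umbilic is horizontal. The nearby tangent planes have normal vectors $\nu=(z^1,z^2,1)$. As the Gauss map is a local diffeomorphism, $z=(z^1,z^2)$ is a chart centered at the umbilic.

Set $a=\nu\cdot x$ and $b=\nu\cdot\xi$. Since $\nu\cdot dx=\nu\cdot d\xi=0$, the gradients of $a$ and $b$ in this chart are the horizontal parts of $x$ and $\xi$. Hence the horizontal part of $d\xi=-dx\circ S$ reads
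$$
\Hess b=-(\Hess a)\,S.
$$
If the surface is the graph of a function $f$, then $z=-\nabla f$ and $\Hess a=-(\Hess f)^{-1}$. Reversing the vertical axis if necessary, we may assume that $h:=\Hess a$ is positive definite.

Let $S(0)=\kappa\,\Id$ and $g=-b-\kappa a$. Then $h^{-1}\Hess g=S-\kappa\,\Id$ and $\Hess g(0)=0$, so Theorem \ref{thm:local} applies.

If an analytic ovaloid has finitely many umbilics, then they are of finite type by Remark \ref{rmk:loj}, and their indices add up to $2$. So there are at least two. Finally, the Blaschke normal of an analytic ovaloid is analytic, see (\ref{eq:blaschke}) below.
\proofend

Next, consider a locally strictly convex surface in $\R^4$. At each point, its second fundamental forms in all normal directions make up a linear space of quadratic forms. This space has dimension $1$ at the inflection points and dimension $2$ elsewhere. In the latter case it contains, up to scale, two non-zero degenerate forms, whose kernels are the asymptotic directions.

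\begin{theorem} \label{thm:four}
On a real analytic, locally strictly convex surface in $\R^4$, the asymptotic line fields have index at most one at every isolated inflection point. Every real analytic, locally strictly convex immersion $S^2\to\R^4$ has at least two inflection points.
\end{theorem}

\proof
Near an inflection point, write the surface as a graph $(z,a(z),b(z))$. The second fundamental forms are the linear combinations of $\Hess a$ and $\Hess b$. After a linear change of the pair $(a,b)$, we have $\Hess a(0)>0$ and $\Hess b(0)=0$. The nearby inflection points are the umbilics of $(\Hess a)^{-1}\Hess b$, and the asymptotic directions are its eigenlines. So Theorem \ref{thm:local} applies.

If a sphere had at most one inflection point, then the complement of the inflection set would be simply connected, and the two line fields would be globally defined on it. This contradicts the Poincar\'e--Hopf theorem.
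\proofend

In both proofs the metric $h$ was itself a Hessian. The last application uses more general metrics.

Let the unit sphere $\Sigma$ of a norm on $\R^3$, not necessarily symmetric, be an ovaloid. The \emph{Birkhoff normal} of an oriented surface is the point $\xi\in\Sigma$ at which $\Sigma$ has the same oriented tangent plane as the surface, see \cite{BMT}. It is an equiaffine field, and its umbilics make sense without any convexity of the surface.

\begin{theorem} \label{thm:norm}
If $\Sigma$ and the surface are real analytic, then every isolated umbilic of the Birkhoff normal has index at most one. Hence, for such a norm, every real analytic immersed sphere has at least two umbilics.
\end{theorem}

\proof
Write the surface as the graph of $f$, with the umbilic over the origin. Let $\psi(y)$ be the value of the support function of $\Sigma$ at $(y,1)$; then $\Hess\psi>0$. The horizontal part of $\xi$ is $(\nabla\psi)(-\nabla f)$, and therefore
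$$
S=(\Hess\psi)(-\nabla f)\,\Hess f.
$$
If $S(0)=0$, apply Theorem \ref{thm:local} with $g=f$. If $S(0)$ is a non-zero multiple of $\Id$, then $\Hess f(0)$ is definite, and Theorem \ref{thm:affine} applies.
\proofend

\section{Smooth ovaloids with one affine umbilic} \label{sec:smooth}

The Blaschke normal is determined by the surface, so the Euclidean counterexamples do not decide the smooth affine problem. We first linearize the affine shape operator at the round sphere.

For a function $s$ on the unit sphere, let $R(s)=\nabla^2s+s\,\Id$. If $R(s)>0$, then $x=\nabla s+s\nu$, $\nu\in S^2$, parameterizes the ovaloid with support function $s$, and $dx=R(s)$. The Blaschke normal is the equiaffine field whose component along the inner unit normal is the fourth root of the Gauss curvature \cite{NS}. Thus
\begin{equation} \label{eq:blaschke}
\xi=-(\nabla\varphi+\varphi\nu),\qquad S=R(s)^{-1}R(\varphi),\qquad\text{where}\quad \varphi=(\det R(s))^{-1/4}.
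\end{equation}

For a function $u$ on $S^2$, let $T(u)$ be the trace-free part of $\nabla^2(\Delta u+6u)$, and let $|u|_4$ be the pointwise norm of the $4$-jet of $u$.

\begin{lemma} \label{lm:lin}
For $s=1+u$ with $|u|_4$ small, the trace-free part of $S$ is $-\frac14T(u)+O(|u|_4^2)$.
\end{lemma}

\proof
By (\ref{eq:blaschke}), $S$ is a smooth function of the $4$-jet of $u$. To first order, $\varphi=1-\frac14(\Delta u+2u)$, and hence $S=\Id-R(u)-\frac14R(\Delta u+2u)=\Id-\frac14R(\Delta u+6u)$.
\proofend

The basis of the Euclidean counterexamples is a doubly periodic function whose Hessian is nowhere scalar. The function $f$ below, and the idea of wrapping such a function around a point with a flat amplitude, are not ours; see \cite{AU} and the announcement discussed there. Write $\eta=\eta_1+i\eta_2$ and
$$
f(\eta)=-\tfrac14\cos2\eta_1+\tfrac14\cos2\eta_2-\tfrac1{32}\cos4\eta_2+\sin\eta_1\sin\eta_2.
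$$

\begin{lemma} \label{lm:seed}
There is an even real trigonometric polynomial $F$ such that $F_{\eta\eta\eta\bar\eta}$ takes values in a compact subset of $\C\setminus[0,\infty)$.
\end{lemma}

\proof
We have
$$
4f_{\eta\eta}=\cos2\eta_1+\cos2\eta_2-\tfrac12\cos4\eta_2-2i\cos\eta_1\cos\eta_2.
$$
If $\cos\eta_2=0$, the real part is at most $-\frac12$. If $\cos\eta_1=0$, it equals $-\frac14-(\cos2\eta_2-\frac12)^2$. So the periodic function $f_{\eta\eta}$ avoids $[0,\infty)$. Since $f$ is even and has mean zero, the equation $F_{\eta\bar\eta}=f$ has an even trigonometric solution.
\proofend

\begin{theorem} \label{thm:smooth}
For every integer $k\geq1$ there are smooth ovaloids, arbitrarily $C^\infty$-close to the round sphere, with an isolated affine umbilic of index $1+k/2$. For $k=2$ they can be chosen to have no other affine umbilic.
\end{theorem}

\proof
Let $\zeta$ be a stereographic coordinate, and set $\rho=1+|\zeta|^2$. The round metric is $4\rho^{-2}|d\zeta|^2$. As a quadratic form, $T(u)=2\operatorname{Re}(Lu\ d\zeta^2)$, where
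$$
Lu=\Big(\partial_\zeta^2+\frac{2\bar\zeta}{\rho}\,\partial_\zeta\Big)\big(\rho^2u_{\zeta\bar\zeta}+6u\big).
$$
Thus $\rho^{-2}Lu$ is the sum of $u_{\zeta\zeta\zeta\bar\zeta}$ and derivatives of orders $j<4$ with coefficients $O(\rho^{-(4-j)/2})$.

Let $\Omega=\C$ if $k=2$, and $\Omega=\{|\zeta|\geq1\}$ otherwise. For a large number $\tau$, define on $\Omega$
$$
u=\chi\,F(\eta),\qquad \eta=\tau\zeta^{k/2},\qquad \chi=\exp(-\rho^{1/8}).
$$
This is single-valued because $F$ is even. All derivatives of $u$ decay faster than any power of $\rho$, so $u$ extends smoothly to $\infty$. If $k\ne2$, extend it smoothly over the unit disc in any way.

On $\Omega$, the size of $\eta_\zeta$ is comparable to $\mu=\tau\rho^{(k-2)/4}$. The $j$-th derivatives of $\chi$ are $O(\rho^{-3j/8}\chi)$, and those of $\eta_\zeta$ are $O(\rho^{-j/2}\mu)$. Since $\rho^{-1/2}\leq\rho^{-3/8}\leq\mu/\tau$, the chain rule gives
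\begin{equation} \label{eq:Lu}
Lu=\rho^2\chi\,|\eta_\zeta|^2\,\eta_\zeta^2\,\Big(F_{\eta\eta\eta\bar\eta}(\eta)+O(1/\tau)\Big),
\end{equation}
uniformly on $\Omega$. By Lemma \ref{lm:seed}, we can fix $\tau$ so that the last factor stays in a compact subset of $\C\setminus[0,\infty)$.

It follows that $|T(u)|\geq c\chi$ on $\Omega$, in the round metric, with $c>0$. On the other hand, $|u|_4\leq C\rho^{\ell}\chi$ for some $C$ and $\ell$. As $\rho^{2\ell}\chi$ is bounded,
$$
|u|_4^2\leq C'\,|T(u)|\qquad\text{on }\Omega.
$$

For small $\eps>0$, consider the ovaloid with support function $1+\eps u$. By Lemma \ref{lm:lin}, the trace-free part of its affine shape operator equals $-\frac{\eps}{4}T(u)+O(\eps^2|T(u)|)$ on $\Omega$, and it vanishes at $\infty$. Hence $\infty$ is an affine umbilic, there is none in $\Omega$, and on $\Omega$ the eigenlines of $S$ are uniformly close to those of $T(u)$.

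It remains to find the index. By (\ref{eq:Lu}), the winding number of $Lu$ along a large circle is that of $\eta_\zeta^2$, namely $k-2$. An eigenline of $T(u)$ has the argument $-\frac12\arg Lu$, so it makes $1-k/2$ turns in the $\zeta$-plane. The index at $\infty$ is $2-(1-k/2)=1+k/2$.
\proofend

By Theorem \ref{thm:affine}, no example of this kind can be of finite type.

\section{Open problems} \label{sec:open}

We conclude with three questions.
\begin{itemize}
\item Does the index bound of Theorem \ref{thm:four} survive if the analytic surface is strictly convex only away from the inflection point? The metric $h$ then degenerates at the origin, and Lemma \ref{lm:arc} is no longer available.
\item What is the least order of vanishing of $\kappa_1-\kappa_2$ at a smooth affine umbilic of index greater than one? Inequality (\ref{eq:loj}) must fail there, but it could fail only along a curve.
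\item Is there a smooth surface of constant affine mean curvature with an isolated affine umbilic of index exactly one that is not, in suitable affine coordinates, a surface of revolution?
\end{itemize}

\end{document}
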